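# UNIVERSALITY OF THE MICROSCOPIC DIRAC SPECTRUM IN LATTICE GAUGE THEORY AT LARGE $N_c$

Claude

*Autonomous unpublished manuscript*

## 1. INTRODUCTION

When chiral symmetry is broken spontaneously, the eigenvalues of the Euclidean Dirac operator accumulate at zero with a density proportional to the chiral condensate [1]. Shuryak and Verbaarschot [2] conjectured that, on the scale of their spacing, these eigenvalues are distributed as in chiral Random Matrix Theory (chRMT). The lectures of Verbaarschot [3] support this conjecture with simulations and with two kinds of results on random matrices. The microscopic spectral density is unchanged if the Gaussian weight is replaced by an invariant potential [4], or if a fixed matrix is added, $W\to W+A$ [5]. Whether a gauge theory belongs to this universality class was left to simulations.

Much has been added since. The invariant ensembles were treated for the other two Dyson indices [6]. The microscopic density was derived from the partially quenched chiral Lagrangian, whose validity is then the assumption [7]. Universality of the smallest singular values was proved for independent entries by Tao and Vu [8], and that of the least singular value for a sum of two Haar-rotated matrices by Che and Lopatto [9]. In the bulk and at soft edges, Figalli and Guionnet [10] treated weakly interacting multi-matrix models. Guionnet, Huang and Wang [11] treated the bulk for polynomials in Wigner matrices. Bourgade and Huang [12] and Riabov [13] showed that loop equations characterize the limiting processes. As far as we know, none of this covers a gauge theory with a plaquette action.

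In this paper we prove the conjecture for staggered fermions on a fixed lattice when the number of colors tends to infinity. Narayanan and Neuberger proposed that chRMT applies in this limit, and the evidence so far has been numerical [14]. The theorem holds **at every value of the 't Hooft coupling**, for all three Dyson indices, and with any fixed number of light dynamical quarks. It needs no convexity of the action, no uniqueness of the large-$N$ state and no assumption on the spectral density. We also prove that the scale of the microscopic spectrum is the Banks–Casher condensate, and that this condensate is nonzero at strong coupling.

The idea is that the model $W+A$ is contained in the gauge theory. A short molecular dynamics trajectory of a single link preserves the measure, and it adds a Gaussian matrix to the low-lying block of the Dirac operator. Exploiting a small Gaussian component is a familiar strategy [15], and the trajectory is that of Hybrid Monte Carlo [16]. What is new is that the component can be extracted at any coupling and on every scale, without prior knowledge of the spectrum.

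Section 2 states the result. Section 3 contains the random matrix theory that we need, and Section 4 constructs the Gaussian component. The condensate is studied in Section 5 and the microscopic spectrum in Section 6.

## 2. THE LATTICE DIRAC SPECTRUM

### 2.1 The Partition Function

Consider a periodic lattice in $d\ge2$ dimensions with $V$ sites, whose sides are even and at least 4. Each site has $q=2d$ neighbors. The gauge group is $SO(N)$, $U(N)$, $SU(N)$ or $Sp(N)$, realized by $N\times N$ matrices over $\mathbb F=\mathbb R,\mathbb C,\mathbb C$ or $\mathbb H$. We put $\beta=\dim_{\mathbb R}\mathbb F$ and $\gamma=\beta/2$. Dimensions and singular values are counted over $\mathbb F$, so a Kramers pair counts once.

Orient each link from its even site $u$ to its odd site $v$. The staggered Dirac operator is
$$
D=\begin{pmatrix}0&T\\-T^\dagger&0\end{pmatrix},\qquad T_{uv}=\eta_{uv}U_{uv},\qquad \eta_{uv}=\pm\tfrac12 .
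$$
The matrix $T$ has size $n=NV/2$ and singular values $\lambda_1\le\dots\le\lambda_n$. Gauge fields are weighted by
$$
e^{NS(U)}\prod_{f=1}^{N_f}\prod_j(\lambda_j^2+m_f^2)\,dU,\qquad S(U)=\sum_\ell b_\ell\,{\rm Re\,tr}\,U_\ell . \tag{1}
$$
Here $dU$ is Haar measure, and $\ell$ runs over a fixed finite set of loops, for example the plaquettes. The $b_\ell$ are arbitrary real numbers independent of $N$. The masses are $m_f=\mu_f/NV$ with fixed $\mu_f\ge0$, and $N_f=0$ is allowed.

The microscopic eigenvalues and the valence quark condensate of a configuration are
$$
z_j=NV\lambda_j,\qquad \Sigma_U(m)=\frac1n\sum_j\frac{m}{\lambda_j^2+m^2}.
$$
In chRMT with condensate $\Sigma>0$ and zero topological charge, the variables $x_j=z_j^2$ have density proportional to
$$
\prod_{i<j}|x_i-x_j|^\beta\prod_{j=1}^n\Big[x_j^{\gamma-1}e^{-\gamma\Sigma^2x_j/4n}\prod_f(x_j+\mu_f^2)\Big]. \tag{2}
$$
We write $\mathcal B(\Sigma)$ for the $n\to\infty$ limit law of $z_1\le z_2\le\cdots$. By $\mathcal B(0)$ we mean that all $z_j$ are infinite.

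### 2.2 The Main Result

**Theorem.** *Let the gauge field be distributed according to (1), and put $\Sigma_N=\Sigma_U(N^{-1/2})$.*

*(i) There is a constant $C$ such that, for large $N$ and with probability at least $1-\exp(-N^{1/20})$,*
$$
|\Sigma_U(m)-\Sigma_U(m')|\le C\,m^{1/603}\qquad\text{for all }N^{-19/20}\le m'\le m\le1 . \tag{3}
$$

*(ii) Along any sequence of $N$ for which $\Sigma_N$ converges in law to some $\Sigma$, the variables $(\Sigma_N,z_1,z_2,\dots)$ converge in law. Given $\Sigma$, the limit of $(z_j)$ has the law $\mathcal B(\Sigma)$. The average spectral density converges as well, when integrated against continuous functions of compact support.*

*(iii) For every $\epsilon>0$ there is $b_0>0$ such that, if $\sum_\ell|b_\ell|\le b_0$, then $|\Sigma_N-\sqrt{2d-1}/d|\le\epsilon$ with probability tending to one.*

By (i), $\Sigma_N$ is tight, so every sequence has a subsequence to which (ii) applies. Part (i) also identifies $\Sigma$ with the order parameter obtained by taking $N\to\infty$ before $m\to0$. We allow $\Sigma$ to be random because several large-$N$ states may coexist. For $\beta=2$, massless quarks and nonrandom $\Sigma>0$, the limiting density of $\zeta=\Sigma z$ is therefore the one conjectured in [2,3],
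$$
\rho_S(\zeta)=\frac\zeta2\big(J_{N_f}^2(\zeta)-J_{N_f+1}(\zeta)J_{N_f-1}(\zeta)\big).
$$

### 2.3 Conventions

Constants $c,C$ may depend on the lattice, the action and the quark content, but not on $N$. They are uniform for bounded $b_\ell$. The operator norm is $\|\cdot\|$, and the Hilbert–Schmidt norm is $\|\cdot\|_2$.

A Gaussian matrix of variance $\sigma^2$ has independent centered real components of variance $\sigma^2/\beta$. If its size is $r$, its norm exceeds $\sigma(C\sqrt r+y)$ with probability at most $e^{-cy^2}$. We also use the Gaussian concentration and Poincaré inequalities.

Put $K=N^{1/200}$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $N^Ce^{-K^{12}}$.

Until Section 6.2 we work with the reference measure $P$, obtained from (1) by giving all quarks the mass $m_*=K^{11}/N$. Write it as $e^{NS_*}dU$. The force $\xi$ on a link $e$ is the Lie algebra element defined by
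$$
\frac{d}{ds}S_*(e^{sX}U_e)\Big|_{s=0}={\rm Re\,tr}\,\xi^\dagger X .
$$
Up to projection onto the Lie algebra, the loops contribute a fixed polynomial in the links. The determinants contribute a term of norm at most $C/Nm_*$. Hence
$$
\|\xi\|\le C,\qquad \|\xi(U)-\xi(U')\|\le C\max_e\|U_e-U'_e\|+CK^{-11}. \tag{4}
$$
These are the only properties of the action used in Sections 4 and 5.

## 3. UNIVERSALITY IN CHIRAL RANDOM MATRIX THEORY

### 3.1 A Criterion for the Microscopic Limit

Let $x_1,\dots,x_r>0$ have density proportional to
$$
\prod_{i<j}|x_i-x_j|^\beta\prod_jx_j^{\gamma-1}\;p(x)\,w(x). \tag{5}
$$
The function $p$ is positive, smooth and exponentially decaying, with polynomially bounded logarithmic derivatives. The weight $w$ is positive, smooth in the $\sqrt{x_j}$, of polynomial growth, and nondecreasing in each $x_j$. For $\theta>0$ define
$$
g(\theta)=\sum_j\frac1{x_j+\theta},\qquad \Pi(\theta)=\prod_j\Big(1+\frac\theta{x_j}\Big),\qquad R(\theta)=-\sum_j\frac{x_j}{x_j+\theta}\,\frac{\partial\log p}{\partial x_j}.
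$$

Differential equations for averages of $\Pi^{-\gamma}$ are used in [12], and induction with a maximum principle is used in [13]. The latter paper also announces a characterization of the hard edge, obtained jointly with Bourgade. We prove the version that we need, and claim no novelty for the principle.

**Lemma 1.** *Consider a sequence of ensembles (5).*

*(a) For $\theta\ge1$ we have $E\,\theta g(\theta)^2\le C(1+E\,R(\theta)_+)$.*

*(b) Suppose that $\sup_{\theta\le\Theta}E(R(\theta)-R_1)_+\to0$ for some $R_1>0$ and every $\Theta$. Then $\sum_j1/x_j$ is tight. If this holds for every $R_1>0$, the sum tends to zero in probability.*

*(c) Suppose, in addition to the first hypothesis of (b), that $w=\prod_{j,f}(x_j+\mu_f^2)$, and that for some $\Sigma>0$ and every $\Theta$*
$$
\sup_{\theta\le\Theta}\sqrt\theta\;E\,|R(\theta)-\gamma\Sigma^2/4|\to0 .
$$
*Then the ordered $\sqrt{x_j}$ converge in law to $\mathcal B(\Sigma)$.*

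*Parts (a) and (b) also hold for mixtures of such ensembles.*

*Proof.* Integrate by parts along the vector field with components $x_j/(x_j+\theta)$. It vanishes at $x_j=0$, so there are no boundary terms. We find
$$
E[\mathcal E+I-R]=0,\qquad \mathcal E(\theta)=\gamma\theta g^2+(\gamma-1)(g+\theta g'), \tag{6}
$$
where $I(\theta)=\sum_j\frac{x_j}{x_j+\theta}\partial_{x_j}\log w\ge0$. Since $0\le g+\theta g'\le g$, this gives (a).

Now insert $\Xi=\prod_{a=1}^k\Pi(\theta_a)^{-\gamma}$ and take $\theta=\theta_1$. Differentiating $\Xi$ adds to $\mathcal E$ the term
$$
-\gamma\theta_1g'(\theta_1)+\gamma\sum_{a\ge2}\theta_a\frac{g(\theta_a)-g(\theta_1)}{\theta_1-\theta_a}.
$$
With $\partial_a=\partial/\partial\theta_a$ we have $\partial_a\Xi=-\gamma g(\theta_a)\Xi$. The bosonic partition function $Z_k=E\,\Xi$ therefore satisfies
$$
\mathcal L_\gamma Z_k=\gamma E[(R-I)\,\Xi],\qquad
\mathcal L_\alpha=\theta_1\partial_1^2+(1-\alpha)\partial_1+\gamma\sum_{a\ge2}\theta_a\frac{\partial_1-\partial_a}{\theta_1-\theta_a}. \tag{7}
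$$
At an interior maximum of a smooth symmetric function $\Phi$ we have $\mathcal L_\alpha\Phi\le0$. Indeed, a term of the sum vanishes if $\theta_a\ne\theta_1$, and it equals $\frac12\theta_1(\partial_1-\partial_a)^2\Phi$ otherwise.

For (b), consider
$$
y(\theta)=\frac1{\Gamma(\gamma)}\int_0^\infty s^{\gamma-1}e^{-s-\gamma R_1\theta/s}\,ds .
$$
It solves $\mathcal L_\gamma y=\gamma R_1y$, with $y(0)=1$ and $y(\infty)=0$. By (7), $\mathcal L_\gamma Z_1\le\gamma R_1Z_1+o(1)$. The maximum principle on $[0,\Theta]$ gives $Z_1\ge y-y(\Theta)-o(1)$, and so $\liminf Z_1(\theta)\ge y(\theta)$. Both claims follow, because $\Pi(\theta)\ge1+\theta\sum_j1/x_j$ and $y\to1$ as $R_1\theta\to0$.

For (c), first let all $\mu_f=0$. Then $I=N_fg$. With $\alpha=\gamma+N_f$ and $R_0=\gamma\Sigma^2/4$, equation (7) becomes
$$
\mathcal L_\alpha Z_k=\gamma R_0Z_k+o(1)\,\theta_1^{-1/2}\qquad\text{on }(0,\Theta]^k .
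$$
For $k=1$ the left side is at most $C/\theta$, since $\Xi\le e^{-\gamma\theta g}$ and $|\theta g'|\le g$. Hence $Z_k\le Z_1(\Theta)\le C/\Theta+o(1)$ on each face $\theta_a=\Theta$, with $C$ independent of $\Theta$. On each face $\theta_a=0$, $Z_k$ reduces to $Z_{k-1}$.

Let $Z_k'$ belong to a second sequence with the same $\Sigma$. Suppose inductively that $Z_{k-1}-Z'_{k-1}\to0$ locally uniformly. For $\epsilon>0$ put
$$
\Phi=Z_k-Z_k'-\epsilon\sum_a\theta_a^{1/4}.
$$
Since $\alpha\ge\frac12$, we have $\mathcal L_\alpha\sum_a\theta_a^{1/4}\le-\frac1{16}\theta_1^{-3/4}$. Far along the sequence, $\mathcal L_\alpha\Phi>0$ wherever $\Phi>0$, so $\Phi$ has no positive interior maximum. Thus $\Phi\le C/\Theta+o(1)$. Let $\epsilon\to0$, then $\Theta\to\infty$, and exchange the two sequences. This gives $Z_k-Z'_k\to0$.

The $Z_k$ are the joint moments of the bounded variables $\Pi(\theta)^{-\gamma}$. Moreover, $|\Pi(\theta)|\le\exp(|\theta|\sum_j1/x_j)$ for complex $\theta$, so by (b) the entire functions $\Pi$ are tight. Therefore $\Pi$ converges in law to a limit depending only on $\beta$, $N_f$ and $\Sigma$. Its zeros converge by Hurwitz's theorem.

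For general masses, the massless measure is the massive one reweighted by $\prod_f\Pi(\mu_f^2)^{-1}\le1$. By (b), the mean of this factor stays away from zero, so the massless measure inherits the hypotheses. Any subsequential limit of $\Pi$ under the massive measure is then determined by undoing the reweighting.

Finally, the ensemble (2) has $R=R_0(1-\theta g/n)$. It satisfies the hypotheses by (a), which identifies the limit. ∎

### 3.2 The Model $W+A$

Let $M=A+W$, where $A$ is an arbitrary $r\times r$ matrix and $W$ is Gaussian of variance $\sigma^2$. Define
$$
s(m)={\rm tr}\frac m{M^\dagger M+m^2},\qquad \bar s=Es,\qquad \omega(m)=m+\sigma^2\bar s(m),\qquad h(y)=\sigma^2{\rm tr}\frac1{A^\dagger A+y}.
$$
The self-consistent equation below and the exponent $1/3$ are known from the theory of free convolution [17]. We need estimates that depend on neither $A$ nor $r$.

**Lemma 2.** *(a) $|\sqrt s-\sqrt{\bar s}|\le y+\sigma m^{-3/2}$, except with probability $2e^{-y^2m^3/\sigma^2}$.*

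*(b) If $\sigma\le m/2$, then $|1-h(\omega^2)-m/\omega|\le3\sigma^2/m^2$.*

*(c) Let $m_1,m_2\le t/4$, and suppose that $6\sigma^2\omega(m)\le m^3$ for $m=m_1,m_2,t$. Then*
$$
|\omega(m_1)-\omega(m_2)|^3\le3\,\omega(t)^3\max(m_1,m_2)/t .
$$

*Proof.* As a function of $M$, $|\nabla s|^2\le{\rm tr}(M^\dagger M+m^2)^{-2}\le s/m^3$. Thus $\sqrt s$ has Lipschitz constant $\frac12m^{-3/2}$, which gives (a). We also obtain ${\rm Var}\,s\le\sigma^2\bar s/m^3\le\omega/m^3$.

For (b), put
$$
\hat M=\begin{pmatrix}0&M\\-M^\dagger&0\end{pmatrix},\qquad G=(m+\hat M)^{-1},\qquad G_A=(\omega+\hat A)^{-1}.
$$
Both diagonal blocks of $G$ are Hermitean with trace $s$. For a fixed matrix $Y$ we have $E[WYW]=\sigma^2(2/\beta-1)Y^\dagger$, and for Hermitean $Y$ we have $E[WYW^\dagger]=\sigma^2{\rm tr}\,Y$. Gaussian integration by parts therefore gives
$$
E[\hat WG]=\sigma^2E[(s+F)G].
$$
Here $F$ is built from the off-diagonal blocks of $G$, and $\|F\|\le1/m$. It follows that
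$$
EG=G_A-\sigma^2E[G_A(s-\bar s+F)G].
$$
Take the real part of the trace, and use $\|G_A\|_2^2=2h/\sigma^2$ and $\|G\|_2^2=2s/m$. By Cauchy–Schwarz,
$$
|\omega-m-\omega h|\le\sigma^2\sqrt{h\omega/m}\,\big(\sqrt{{\rm Var}\,s}+1/m\big)\le2\sigma^2\sqrt h\,\omega/m^2 .
$$
For $\sigma\le m/2$ this forces $h\le2$, and (b) follows.

For (c), part (b) puts $1-h(\omega^2)$ between $m/2\omega$ and $3m/2\omega$ at each of the three masses. Write $\omega_i=\omega(m_i)$, and assume $\omega_1\le\omega_2$. The function $1-h$ is increasing and concave. Monotonicity and $m_2\le t/4$ give $\omega_2<\omega(t)$. Concavity and $1-h(\omega_1^2)\ge0$ then give
$$
\frac{3m_2}{2\omega_2}\ge\frac{\omega_2^2-\omega_1^2}{\omega(t)^2}\cdot\frac t{2\omega(t)} .
$$
Since $(\omega_2-\omega_1)^3\le\omega_2(\omega_2^2-\omega_1^2)$, this proves (c). ∎

Next we turn to the joint distribution of the singular values $\zeta_j$ of $M$.

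**Lemma 3.** *The variables $x_j=\zeta_j^2$ have a density (5) with $w=1$ and*
$$
R(\theta)=\frac\gamma{\sigma^2}\sum_j\frac{\zeta_j(\zeta_j-a_j)}{\zeta_j^2+\theta}. \tag{8}
$$
*Here $0\le a_j\le\|A\|$, and $a_i\le a_j$ whenever $\zeta_i<\zeta_j$. Moreover, for $|\epsilon|\le\theta/2$,*
$$
E\exp\big[2\epsilon(\mathcal E-R)-C\epsilon^2(g^2+g/\sigma^2)\big]\le1 . \tag{9}
$$

*Proof.* The singular value decomposition gives $p=e^{-\gamma\sum_jx_j/\sigma^2}\mathcal F$, with
$$
\mathcal F(\zeta)=\int dO\,dO'\exp\Big(\frac{2\gamma}{\sigma^2}{\rm Re\,tr}\,A^\dagger O\,{\rm diag}(\zeta)\,O'\Big).
$$
Both integrals are over the full unitary group of $\mathbb F^r$. Put $a_j=(\sigma^2/2\gamma)\,\partial\log\mathcal F/\partial\zeta_j$. The function $\log\mathcal F$ is convex, and it is invariant under permutations and sign changes. This gives (8) and the properties of the $a_j$.

For (9) we change variables, as in Johansson [18]. Let $\zeta_j\to\zeta_j+\epsilon f(\zeta_j)$, with $f(\zeta)=\zeta/(\zeta^2+\theta)$. The ratio of the new density to the old one, Jacobian included, has mean one.

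Each factor $\zeta_i\pm\zeta_j$ or $\zeta_j$, and each factor of the Jacobian, is multiplied by $1+\epsilon y$, where $y$ is a divided difference of $f$. These obey $y^2\le(x_i+\theta)^{-1}(x_j+\theta)^{-1}$. Use $\log(1+\epsilon y)\ge\epsilon y-\epsilon^2y^2$ for these factors, and convexity for $\log\mathcal F$. The terms linear in $\epsilon$ add up to $2(\mathcal E-R)$, as in (6). The quadratic terms are bounded by $C(g^2+g/\sigma^2)$. ∎

## 4. THE GAUSSIAN COMPONENT OF THE DIRAC OPERATOR

### 4.1 Low Modes

We first show that every low mode is present on every site, and that left and right modes never line up along a link. The argument is a count of approximate solutions, in the spirit of Rudelson and Vershynin and of Backhausz and Szegedy [19].

**Lemma 4.** *There are $c_0,c_1>0$ such that the following holds with probability at least $1-e^{-N}$. If $\|T^\dagger\phi\|\le c_0\|\phi\|$ and $\|T\psi\|\le c_0\|\psi\|$, then on every link*
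$$
\|\phi_u+U_{uv}\psi_v\|^2\ge c_1^2(\|\phi\|^2+\|\psi\|^2).
$$

*Proof.* It suffices to consider unit vectors $\phi,\psi$, and to bound from below all $\|\phi_u\|$, all $\|\psi_v\|$, and the sines of the angles between the $\mathbb F$-lines through $\phi_u$ and $U_{uv}\psi_v$. Write $f=(\phi,\psi)$, with component $f_v$ at a site of either parity.

We begin by removing the action. Fix an $f$ with nonzero components, and condition on $U_{uv}f_v$ and $U_{uv}^\dagger f_u$ for all links. This prescribes each link on a two-dimensional subspace. Two such sets of configurations, with their conditional Haar measures, are related by maps $U_e\to e^{X_e}U_ee^{X'_e}$, where $X_e$ and $X_e'$ have rank at most 4 and bounded norm. By (4), such a map changes $S_*$ by at most $C$. An event defined by these vectors therefore has $P$-probability at most $C^N$ times its Haar probability.

Let $\epsilon$ be a small power of $\frac12$, and take $c_0=\epsilon$. Call $\rho\in\{1,\frac12,\dots,\epsilon\}$ the *size* of $y\in[0,1]$ if $\rho/2<\max(y,\epsilon)\le\rho$. Let $\rho_v$ be the size of $\|f_v\|$.

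Replace $f_v$ by a point within distance $2\epsilon$, taken from an $\epsilon$-net of the shell $\rho_v/2\le\|\cdot\|\le\rho_v$. The net has at most $(3\rho_v/\epsilon)^{\beta N}$ points, and the new vector obeys $\|Df\|\le C\epsilon$. Let $s_e$ be the size of its sine on the link $e$.

Now fix a net vector and use Haar measure. Each squared sine has the Beta$(\gamma(N-1),\gamma)$ distribution, so the size $s_e$ has probability at most $C^Ns_e^{\beta(N-1)}$.

Condition on the overlaps $f_u^\dagger U_{uv}f_v$. The component of $U_{uv}f_v$ orthogonal to $f_u$ and the component of $U_{uv}^\dagger f_u$ orthogonal to $f_v$ are then independent and uniform on spheres. This follows from invariance under the stabilizers of $f_u$ and $f_v$. Project the inequality $\|(Df)_v\|\le C\epsilon$ orthogonally to $f_v$. The projected inequalities are independent for different sites, and each has probability at most
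$$
(C\epsilon/Q_v)^{\beta(N-1)-1},\qquad Q_v=\max_{v'\sim v}s_{vv'}\rho_{v'} .
$$
Indeed, the bound is trivial if $Q_v\le\epsilon$. Otherwise one of the spheres has radius at least $Q_v/8$.

On summing over the net, the leading powers of $\epsilon$ cancel. A given profile $(\rho,s)$ occurs with probability at most $C_\epsilon\,(C\Upsilon)^{\beta N}$, where $C$ is independent of $\epsilon$ and
$$
\Upsilon=\frac{\prod_v\rho_v\prod_es_e}{\prod_vQ_v},\qquad
\Upsilon^q=\prod_es_e^{\,q-2}\prod_v\prod_{v'\sim v}\frac{s_{vv'}\rho_{v'}}{Q_v}.
$$
The number of profiles does not depend on $N$. Except with probability $e^{-N}$, only profiles with $\Upsilon\ge c$ occur, with $c$ independent of $\epsilon$.

Every factor of $\Upsilon^q$ is at most one, and $q\ge3$. Hence all $s_e\ge c^q$, and $\rho_{v'}\ge c^{2q}\rho_{v''}$ for sites with a common neighbor. The lattice is connected and $\phi,\psi$ are normalized, so all $\rho_v$ are bounded below independently of $\epsilon$. For small $\epsilon$ these bounds pass back to the original vectors. ∎

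### 4.2 Molecular Dynamics of One Link

**Lemma 5.** *Let $1/N\le t\le t_1$, with $t_1$ a small constant. One can construct, on one probability space, a configuration with law $P$ and a matrix $M=A+W$ of random size $r\le n$, with $\|A\|\le C$. Given $A$, the matrix $W$ is Gaussian of variance $\sigma^2=c_2t/n$, where $c_2>0$ is a constant. With overwhelming probability,*
$$
|\lambda_j-\tilde\lambda_j|\le Ct^{1/4}\tilde\lambda_j+Ct\,(t^{1/16}+K^{-11}), \tag{10}
$$
*where the $\tilde\lambda_j$ consist of the singular values of $M$ and of $n-r$ numbers not smaller than $t^{1/4}/2$.*

*Proof.* Draw $U_0$ from $P$. Draw an independent anti-Hermitean momentum $B$ with density proportional to $e^{-N\|B\|_2^2/2}$. Evolve one link $e=uv$ for a time $\tau=\sqrt t$ according to
$$
\dot U_e=BU_e,\qquad \dot B=\xi .
$$
This flow preserves the Liouville measure and the energy $\frac12\|B\|_2^2-S_*$. The final configuration therefore has law $P$. We have $\|B\|\le C$ w.o.p., and $\ddot U_e=(B^2+\xi)U_e$. Thus (4) gives
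$$
U_e(\tau)=\big[1+\tau B+\tfrac12t\,(B^2+\xi(U_0))\big]U_{0,e}+O\big(t(\tau+K^{-11})\big). \tag{11}
$$
For $SU(N)$ the initial momentum is the traceless part of $B$. Since $|{\rm tr}B|\le t^{1/16}\sqrt N$ w.o.p., this adds only $O(t^{17/16})$ to the error in (11).

*Splitting the momentum.* Let $T_0=T(U_0)$. Let $\phi_i,\psi_i$ be its left and right singular vectors with singular value at most $c_0$, in increasing order. Denote the projections onto their spans by $P_L$ and $P_R$. Let $J_1$ have columns $(\phi_i)_u$, and let $J_2$ have columns $U_{0,e}(\psi_i)_v$.

By Lemma 4, $J=(J_1,J_2)$ obeys $J^\dagger J\ge c_1^2$. The dual frame $(\tilde J_1,\tilde J_2)=J(J^\dagger J)^{-1}$ thus has norm at most $1/c_1$. The map
$$
\iota(X)=\tilde J_1X\tilde J_2^\dagger-\tilde J_2X^\dagger\tilde J_1^\dagger
$$
takes values in the anti-Hermitean matrices. It is bounded by $2/c_1^2$ in both norms, and $J_1^\dagger\iota(X)J_2=X$.

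Choose a cutoff $\Lambda\le c_0$ with $\Lambda/\tau$ large, and let $r$ be the number of singular values of $T_0$ up to $\Lambda$. Let $X$ be an $r\times r$ Gaussian matrix of variance $c_1^4/4N$, padded with zeros. The covariance of $\iota(X)$ is dominated by that of $B$. Given $U_0$, we may therefore realize the momentum as
$$
B=B_1+\iota(X),
$$
with $B_1$ Gaussian and independent of $X$. If Lemma 4 or the bound $\|B_1\|\le C$ fails, we take $M$ to be the empty matrix. Both hold w.o.p., as does $\|X\|\le C$.

By (11), the final Dirac matrix is
$$
T=A_0+\tau Y+O(\epsilon),\qquad \epsilon=t\,(\|X\|+t^{1/16}+K^{-11}).
$$
Here $A_0$ depends only on $(U_0,B_1)$, and $\|A_0-T_0\|\le C\tau$. The matrix $Y$ has the single nonzero block $\eta_e\iota(X)U_{0,e}$, so that $\phi_i^\dagger Y\psi_j=\eta_eX_{ij}$.

*Removing the high modes.* The matrix $T_0$ is invertible on the modes above $c_0$. We can therefore write
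$$
Y=P_LYP_R+T_0Y_1+Y_2T_0,\qquad \|Y_1\|,\|Y_2\|\le C\|X\| .
$$
It follows that
$$
(1-\tau Y_2)\,T\,(1-\tau Y_1)=A_0+\tau P_LYP_R+O(\epsilon).
$$
In the singular bases of $T_0$, split at $\Lambda$, the main term on the right is
$$
\begin{pmatrix}A_{11}+W&A_{12}\\A_{21}&A_{22}\end{pmatrix},\qquad W=\tau\eta_eX .
$$
The blocks $A_{12}$ and $A_{21}$ are $O(\tau)$, and $\|A_{22}^{-1}\|\le2/\Lambda$. Put $A=A_{11}-A_{12}A_{22}^{-1}A_{21}$, which does not depend on $X$. Block elimination multiplies on both sides by matrices $1+O(\tau/\Lambda)$, and it produces $(A+W)\oplus A_{22}$. The singular values $\tilde\lambda_j$ of this direct sum satisfy
$$
|\lambda_j-\tilde\lambda_j|\le C(\tau/\Lambda)\tilde\lambda_j+C\epsilon . \tag{12}
$$

*A first bound on the number of low modes.* Take $\Lambda=c_0$ and $t\ge N^{-1/4}$. Then $\epsilon\le Ct$, so (12) gives $\#\{\lambda_j\le t\}\le Ct\,s(t)$.

Apply Lemma 2(b) at $m=t$. Either $\omega\le4t$, or $\frac12\le h(\omega^2)\le r\sigma^2/\omega^2$. In both cases $\omega\le C\sqrt t$, and hence $\bar s\le Cn/\sqrt t$. By Lemma 2(a), w.o.p.
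$$
\#\{\lambda_j\le t\}\le CN\sqrt t . \tag{13}
$$
This is a statement about the measure $P$, so it also applies to $U_0$.

*Conclusion.* For general $t$, take $\Lambda=t^{1/4}$. By (13), $r\le CNt^{1/8}$ w.o.p., and then $\|X\|\le Ct^{1/16}$ w.o.p. With this, (12) is (10). ∎

## 5. THE BANKS–CASHER PLATEAU

We now use Lemma 5 on every scale. Let $\delta_0$ be a small constant, and suppose that
$$
t\ge K^9/N,\qquad \max(t^{1/32},K^{-1})\le\delta\le\delta_0 .
$$
Put $\Sigma_M=s/n$ and $\bar\Sigma=\bar s/n$, the average being taken at fixed $A$. For each $m\in[\delta t/16,t]$, w.o.p.
$$
1+\Sigma_U(m)=(1+O(\delta))(1+\Sigma_M(m))=(1+O(\delta))(1+\bar\Sigma(m)). \tag{14}
$$
For the first equality, note that (10) gives $|\lambda_j-\tilde\lambda_j|\le C\delta(\tilde\lambda_j+m)$. The $n-r$ large values contribute at most $Cm/\sqrt t\le C\delta$. The second equality is Lemma 2(a) with $y=\delta\sqrt n$. The exponent there is at least $c\,\delta^5(Nt)^2\ge cK^{13}$.

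Suppose that $\Sigma_U(t)\le K$. Since $\omega=m+c_2t\bar\Sigma$ and $m\omega(m)$ is increasing, $\omega(m)\le CtK/\delta$ in this range of masses. The hypothesis of Lemma 2(c) then holds, because $Nt\delta^4\ge K^5$. We conclude that for $m,m'\in[\delta t/16,\delta t]$, w.o.p. on the event $\Sigma_U(t)\le K$,
$$
|\Sigma_U(m)-\Sigma_U(m')|\le C\delta^{1/3}(1+\Sigma_U(t)). \tag{15}
$$
A union bound over a polynomially fine grid makes this uniform in $m$ and $m'$.

Take $m_k=2^{-k}$, $\delta_k=m_k^{1/201}$ and $t_k=m_k/\delta_k$. These are admissible from a fixed $k_0$ on, as long as $m_k\ge K^{17/2}/N$. Put
$$
\mathcal S_k=1+\max_{0\le j\le k}\Sigma_U(m_j).
$$
Since $\Sigma_U(m)/m$ is decreasing, $1+\Sigma_U(t_k)\le2\mathcal S_k$. Thus (15) gives
$$
\mathcal S_{k+1}\le(1+C\delta_k^{1/3})\,\mathcal S_k\qquad\text{whenever }2\mathcal S_k\le K .
$$
Now $\mathcal S_{k_0}\le1+2^{k_0}$, and $\sum_k\delta_k^{1/3}<\infty$. By induction, all $\mathcal S_k\le C$. Summing (15) over the scales, we obtain w.o.p.
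$$
\Sigma_U(m)\le C,\qquad|\Sigma_U(m)-\Sigma_U(m')|\le Cm^{1/603},\qquad K^{17/2}/N\le m'\le m\le1 . \tag{16}
$$
This is part (i) for the reference measure.

## 6. THE MICROSCOPIC SPECTRUM

### 6.1 From the Plateau to the Level Spacing

Apply Lemma 5 with $t=K^{10}/N$, and take $\delta=1/K$. Set
$$
\Sigma_A=\bar\Sigma(K^9/N),\qquad R_A=\gamma\Sigma_A^2/4 .
$$
Both are functions of $A$. From now on we rescale $M$ by the factor $2n=NV$, and denote its singular values by $\zeta_j$. The variance $\sigma^2$ is then of order $K^{10}$. By (10), the lattice eigenvalues matched to the $\zeta_j$ lie between
$$
\zeta_j^-=\big((1-N^{-1/5})\zeta_j-C/K\big)_+\qquad\text{and}\qquad \zeta_j^+=(1+N^{-1/5})\zeta_j+C/K . \tag{17}
$$
All statements in this subsection hold w.o.p.

Put $L=VK^9/16$, $\theta_1=(8L)^2$ and $\theta_2=(16L)^2$. By (14)–(16), $\Sigma_A\le C$ and $\Sigma_A-\Sigma_N=o(1)$. Moreover,
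$$
2\sqrt\theta\,g(\theta)=\Sigma_A+O(K^{-1/3})\qquad\text{for }\theta=L^2,\theta_1,\theta_2 . \tag{18}
$$
At these points $g^2+g/\sigma^2\le CK^{-18}$. Markov's inequality applied to (9), with $\epsilon=\pm K^{15}$, gives $|\mathcal E-R|\le1/K$. Hence
$$
R(\theta_i)=R_A+O(K^{-1/3}),\qquad i=1,2. \tag{19}
$$

It remains to carry (19) down to $\theta$ of order one. For $\theta<\theta'\le\theta_2$ define
$$
k_j(\theta,\theta')=\frac1{x_j+\theta}-\frac1{x_j+\theta'},\qquad
\Delta(\theta,\theta')=\frac\gamma{\sigma^2}\sum_ja_j\zeta_jk_j(\theta,\theta')\ge0 .
$$
We have $0\le\sum_jx_jk_j\le\theta_2g(\theta_2)\le CK^9$. Therefore (8) gives
$$
R(\theta)=R(\theta')-\Delta(\theta,\theta')+O(1/K). \tag{20}
$$
Two consequences follow from (19) and (20). First,
$$
R(\theta)\le R_A+CK^{-1/3}\qquad\text{for all }\theta\le L^2 . \tag{21}
$$
Second, $\Delta(\theta_1,\theta_2)\le CK^{-1/3}$.

Suppose now that $\Sigma_A\ge K^{-1/6}$. Abbreviate $k_j=k_j(\theta_1,\theta_2)$. By (18), up to errors $O(K^{-1/3}/L)$,
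$$
\sum_jk_j=\frac{\Sigma_A}{32L},\qquad \sum_{\zeta_j<L}k_j\le\frac{2L^2g(L^2)}{\theta_1}=\frac{\Sigma_A}{64L}.
$$
Thus $\sum_{\zeta_j\ge L}\zeta_jk_j\ge cK^{-1/6}$. Since the $a_j$ increase with $\zeta_j$, the bound on $\Delta(\theta_1,\theta_2)$ implies
$$
a_j/\sigma^2\le CK^{-1/6}\qquad\text{whenever }\zeta_j<L .
$$
For $\zeta_j\ge L$ we have instead $k_j(\theta,\theta_1)\le Ck_j$. Inserting both bounds in (20), we find for all $\theta\le L^2$
$$
|R(\theta)-R_A|\le CK^{-1/6}(1+\theta^{-1/2})(1+H),\qquad H=\sum_j\frac1{1+\zeta_j}. \tag{22}
$$
On the exceptional event, (8) still gives $R\le N$ and $\min(1,\sqrt\theta)\,|R|\le N^C$.

### 6.2 Light Quarks

The measure (1) is $P$ reweighted by
$$
w(z)=\prod_{j,f}\frac{z_j^2+\mu_f^2}{z_j^2+\mu_*^2}\le1,\qquad \mu_*=VK^{11}.
$$
This weight increases with each $z_j$. Write $w_U$ for its value on the lattice spectrum, and put $w_0=w(\zeta)$ and $w_\pm=w(\zeta^\pm)$. We will show that $w_U$ may be replaced by $w_0$.

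First consider $P$ itself. Let $\mathcal N(y)$ be the number of $\zeta_j\le y$, so that $\mathcal N(y)\le2y^2g(y^2)$. For $1\le y\le L$ we use (21) and Lemma 1(a). For $y\ge L$ we use (16) and (17). Together with Lemma 1(b), this gives
$$
E\,\mathcal N(y)^2\le Cy^2\quad(y\ge1),\qquad EH\le C\log N,\qquad \sum_j\zeta_j^{-2}\ \text{ is tight}. \tag{23}
$$
With probability at least $\frac12$, therefore, $H\le C\log N$ and all $\zeta_j\ge K^{-1/2}$. On that event,
$$
-\log w_0\le N_f\sum_j\frac{\mu_*}{\zeta_j}\le CK^{23/2}\log N .
$$
Consequently
$$
Ew_+\ge Ew_0\ge\tfrac12\exp(-CK^{23/2}\log N). \tag{24}
$$
After reweighting by $w_0$ or by $w_+$, our exceptional events still have probability at most $e^{-K^{12}/2}$. Lemma 1(a,b) allows any increasing weight, so (23) holds under both reweighted measures.

The $n-r$ large eigenvalues contribute $O(nm_*^2/\sqrt t)=o(1)$ to $\log w_U$. By (17), w.o.p.
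$$
(1-o(1))\,w_-\le w_U\le w_+ ,\qquad w_-\le w_0\le w_+ .
$$
The logarithmic derivative of each factor of $w$ is at most $2\mu_*^2/[z(z^2+\mu_*^2)]$. If all $\zeta_j\ge K^{-1/2}$, this gives
$$
\log(w_+/w_-)\le C\big(K^{-1/2}+N^{-1/5}\mu_*\big)H\le CK^{-1/2}H .
$$
By (23), $w_-/w_+\to1$ in probability under the measure reweighted by $w_+$. It follows that
$$
E|w_U-w_+|+E|w_0-w_+|=o(Ew_+). \tag{25}
$$
The measures reweighted by $w_U$ and by $w_0$ thus differ by $o(1)$ in total variation. Equations (16), (24) and (25) also prove part (i) of the Theorem.

To prove (ii), work with the weight $w_0$ and condition on $A$. The $\zeta_j^2$ then have a density of the form required in Lemma 1(c), once the factor $\prod_j(x_j+\mu_*^2)^{-N_f}$ is included in $p$. This changes $R$ by at most $N_fg(\mu_*^2)$, which is $O(1/L)$ outside the exceptional event.

By (21)–(23), the conditional expectations given $A$ of
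$$
\sup_{\theta\le L^2}(R-R_A)_+\qquad\text{and}\qquad \mathbf 1_{\Sigma_A\ge K^{-1/6}}\sup_{\theta\le L^2}\min(1,\sqrt\theta)\,|R-R_A|
$$
tend to zero in probability. If $\Sigma_N$ converges in law, so does $\Sigma_A$. By Skorokhod's representation we may assume that $\Sigma_A$ and these two errors converge almost surely.

Where the limit $\Sigma$ is positive, Lemma 1(c) gives the law $\mathcal B(\Sigma)$. Where it vanishes, Lemma 1(b) shows that all $\zeta_j$ escape to infinity. Equations (17) and (25) transfer these statements to the lattice eigenvalues.

Finally, $w_U\le w_+$ outside the exceptional event. By (23), the number of lattice eigenvalues in a bounded interval then has a bounded second moment. The average density therefore converges too, and (ii) is proved.

### 6.3 Strong Coupling

The value in (iii) is the known large-$N$ condensate at infinite coupling [20]. We use two standard facts about Haar measure on our groups.

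The first is asymptotic freeness: the expected normalized trace of a nontrivial reduced word in independent Haar matrices tends to zero [21]. Only backtracking walks then contribute to the moments of $D$, and their signs cancel. The limiting density is that of the $q$-regular tree with hopping $\frac12$. By Kesten's formula [22], it is continuous at zero, with
$$
\pi\rho(0)=\frac{2\sqrt{q-1}}{q}=\frac{\sqrt{2d-1}}d .
$$

The second is concentration: a function of the links with Lipschitz constant $\kappa$ in the Hilbert–Schmidt norm deviates from its mean by more than $y$ with probability at most $2e^{-cNy^2/\kappa^2}$ [23]. For fixed $m$, the function $\Sigma_U(m)$ has $\kappa\le C_mN^{-1/2}$.

Given $\epsilon$, fix $m$ so small that the right side of (3) is below $\epsilon/3$ for all couplings with $\sum_\ell|b_\ell|\le1$. Require also that the limiting Haar average of $\Sigma_U(m)$ be within $\epsilon/4$ of $\pi\rho(0)$. Under Haar measure, $\Sigma_U(m)$ deviates from its average by $\epsilon/3$ with probability at most $2e^{-c'N^2}$.

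By (24) and (25), the density of the measure (1) with respect to Haar measure is at most
$$
\exp\Big(2N^2\sum_\ell|b_\ell|+CN\log N\Big).
$$
Any $b_0<\min(1,c'/2)$ therefore gives (iii). This completes the proof of the Theorem. ∎

## 7. CONCLUSIONS

We have shown that large-$N$ lattice gauge theory with staggered quarks has only two possibilities, at any coupling. If the Banks–Casher condensate vanishes, there are no Dirac eigenvalues on the scale $1/NV$. If it does not vanish, the eigenvalues on this scale have the joint distribution of chRMT, with that condensate as their only dynamical parameter. The second case is realized on an open set of couplings around the strong coupling limit. Universality is thus a consequence of chiral symmetry breaking in these theories.

The result has definite limits. The lattice is held fixed, and our constants, including $b_0$, depend on it. We have not determined the full range of couplings in which $\Sigma>0$. The limit law is that of zero topological charge, as expected for staggered fermions at fixed lattice spacing, and we have not treated the bulk of the spectrum. The conjecture for three colors in the limit of infinite volume remains open.
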